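\documentclass{amsproc}
\usepackage{mathrsfs,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cz}{{\mathbb C}}
\newcommand{\nz}{{\mathbb N}}
\newcommand{\rz}{{\mathbb R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\scrC}{\mathscr{C}}
\newcommand{\scrL}{\mathscr{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
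\newcommand{\re}{\operatorname{Re}}
\newcommand{\spk}[1]{\langle#1\rangle}

\begin{document}
\title[Resolvents of Edge Pseudodifferential Operators]{Resolvents of Pseudodifferential Operators\\ on Manifolds with Edges and on Stratified Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study pseudodifferential operators of positive order, including Green terms with discrete asymptotics, in the edge calculus of a compact stratified space of arbitrary depth. We characterize their sectors of minimal growth and prove that in every such sector the resolvent trace has a complete asymptotic expansion. The same method gives the complete heat trace expansion of the fractional Laplacian on any polytope.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

The behaviour of $\Tr(A-\lambda)^{-N}$ for large $\lambda$ governs a good part of the spectral geometry of an elliptic operator $A$. A complete asymptotic expansion of this function yields the short time expansion of the heat trace and the meromorphic continuation of the $\zeta$-function. For differential operators on compact manifolds, without or with boundary, such expansions go back to Seeley \cite{Seel67}, \cite{Seel69}, who treated the spectral parameter as an additional covariable.

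For a pseudodifferential operator this device fails, because its homogeneous symbols are singular at $\xi=0$. Grubb's calculus \cite{Grub} measures the defect by a regularity number, and this number limits how many terms of the expansion the calculus produces. On closed manifolds the complete expansion was found by Grubb and Seeley \cite{GrSe}; it contains additional terms of a global nature. A recent calculus of this kind for boundary problems is given in \cite{Seil24}.

A manifold with edge is locally the product of a Euclidean space and a cone. Pseudodifferential calculi on such spaces are due to Schulze \cite{Schu} and Mazzeo \cite{Mazz}. If the base of the cone is allowed to be singular in turn, one arrives at stratified spaces, to which Albin and Gell-Redman \cite{AGR} extended Mazzeo's calculus. Trace expansions for differential operators of Laplace type were obtained by Br\"uning and Seeley \cite{BrSe} for edges and, under Witt type conditions, in \cite{AGR} and by Hartmann, Lesch and Vertman \cite{HLV} for stratified spaces. For pseudodifferential operators the closest result is that of Gil and Loya \cite{GiLo}, who treat isolated conical singularities. An edge of positive dimension brings a new difficulty: the operator-valued symbols along the edge live on two scales, one given by the edge covariable alone and one by covariable and parameter together. Seiler \cite{Seil18} built a calculus with these two scales for singular Green operators on the half-space, and proposed it as a step towards resolvents of pseudodifferential operators on manifolds with edges.

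This paper answers the two basic questions about these resolvents: when they exist with minimal growth, and how their traces behave. We do so on compact stratified spaces of any dimension $n$ and any depth. The operator $A$ belongs to the edge calculus, has real order $m>0$, and acts between weighted Sobolev spaces. It need not be scalar or self-adjoint, and its indicial roots may vary along the strata. It may contain Green terms, whose kernels expand near a stratum in powers $x^ax'^b$ of the radial variables, with logarithms. Theorem \ref{thm:elliptic} states that a closed sector $\Sigma$ is of minimal growth for $A$ if and only if $A_p-\lambda$ is invertible for all $0\ne\lambda\in\Sigma$ and all points $p$, where $A_p$ is the model of $A$ on the tangent cone at $p$. Our main result, Theorem \ref{thm:main}, states that in this case, for large $N$ and with $\mu=|\lambda|^{1/m}$,
\begin{equation}\label{eq:intro}
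 \Tr(A-\lambda)^{-N}\sim\sum_{z\in(n-\nz_0)\cup(-\calN)}\ \sum_{k=0}^{k_z}
 c_{zk}\Big(\frac{\lambda}{|\lambda|}\Big)\,\mu^{z-mN}\log^k\mu .
\end{equation}
Here $\calN$ is the additive semigroup generated by the numbers $m+j$ and $m+1+a+b+j$, $j\in\nz_0$. Complete heat trace expansions and meromorphic $\zeta$-functions follow. We also obtain the complete heat trace expansion for the Dirichlet problem of a strongly elliptic pseudodifferential operator on a polytope (Theorem \ref{thm:polytope}). For the fractional Laplacian on such a domain the best earlier result we know is the two-term formula of Ba\~nuelos, Kulczycki and Siudeja \cite{BKS} for Lipschitz domains.

The proof of \eqref{eq:intro} uses no parametrix. Dilation about a point of a stratum is an approximate symmetry of $A$; this is Schulze's twisted homogeneity. Since commutators have trace zero, each stratum gives a differential equation in $\mu$ for the traces of products $RB_1R\cdots B_NR$, $R=(A-\lambda)^{-1}$, modulo products that are better near this stratum. After passing through all strata in order of increasing dimension, only products with a large total loss of order remain. Finite regularity enters at this point, since a single factor gains only a bounded power of $\mu$, however low its order. But either many factors have lost order and the product is small, or one factor is nearly smoothing and cuts the product into two pieces, to which the argument applies again. The use of commutators in place of a parametrix is due to Higson \cite{Higs}, for differential operators on closed manifolds; see also \cite{Gaut}. It is akin to Bernstein's functional equation \cite{Bern} and to Melrose's description of polyhomogeneity by radial vector fields \cite{Melr}. What we add is the passage through the strata and the cutting argument. Theorem \ref{thm:elliptic} is proved by freezing coefficients, as in Simonenko's local principle \cite{Simo}.

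We do not construct a symbolic calculus for the resolvent, and we do not compute the coefficients in \eqref{eq:intro}. Additional trace and potential conditions along the strata are not considered, and the exponents $a,b$ of the Green terms are constant.

Sections \ref{sec:chains} and \ref{sec:expansion} develop the method for operators in Hilbert spaces. Section \ref{sec:edge} recalls the edge calculus and verifies the hypotheses of the method. Ellipticity is the subject of Section \ref{sec:elliptic}, the trace expansions are collected in Section \ref{sec:traces}, and Section \ref{sec:polytope} treats polytopes. Two appendices contain a lemma on Euler's differential equation and the facts on weighted Sobolev spaces that we use.

\textbf{Conventions:} Throughout, $\mu=|\lambda|^{1/m}$, and $\theta=\mu\partial_\mu$ is the radial derivative, which equals $m\lambda\partial_\lambda$ on holomorphic functions. We write $f\preceq g$ if $f\le Cg$ with a constant independent of $\lambda$ and of the vectors involved. A product of spaces, such as $I^2$ or $I\calB$, means the set of finite sums of products.

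\section{Chains of resolvents}\label{sec:chains}

\subsection{The abstract framework}

Let $V_+$ and $V_-$ be Hilbert spaces, densely and continuously embedded in a Hilbert space $H$. Then $H$ is contained in the antiduals $V_\pm^*$. Fix $\gamma_+>0$ and $\gamma_-\ge0$, and put $m=\gamma_++\gamma_-$. On $V_\pm$ we use the norms
 $$\|u\|_\mu=\|u\|_{V_\pm}+\mu^{\gamma_\pm}\|u\|_H.$$
The dual norms on $V_\pm^*$ and the resulting operator norms are also denoted by $\|\cdot\|_\mu$.

\begin{definition}\label{def:growth}
A closed sector $\Sigma\subset\cz$ with vertex $0$ is of minimal growth for $A\in\scrL(V_+,V_-^*)$ if, for some $\mu_0\ge1$, the inverse $R=R(\lambda)=(A-\lambda)^{-1}$ exists and satisfies $\|R\|_\mu\preceq1$ for all $\lambda\in\Sigma$ with $\mu\ge\mu_0$.
\end{definition}

This implies $\|R\|_{\scrL(H)}\preceq|\lambda|^{-1}$. For $V_-=H$ and $\gamma_-=0$ it is the usual notion. If $V_+=V_-$, $\gamma_+=\gamma_-$, and $A$ satisfies G\aa rding's inequality, then by the Lax--Milgram lemma some sector $\{|\arg\lambda|\ge\vartheta\}$ with $\vartheta<\pi/2$ is of minimal growth.

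A scale is a sequence of Hilbert spaces $\calS^0\supset\calS^1\supset\ldots$ with continuous inclusions. An operator on it has order $r$ if it is bounded from $\calS^{l+r}$ to $\calS^l$ for every $l$. In this section and the next, $\Sigma$ is of minimal growth for $A$, and the following holds with some $\delta>0$.

\begin{itemize}
\item[(A1)] The embedding $V_+\to H$ belongs to the Schatten class of some exponent $N_0\in\nz$.

\item[(A2)] $\calA$ is a commutative real algebra of bounded self-adjoint operators on $H$ which contains $1$ and preserves $V_\pm$. The subspaces $\calB_0\supset\calB_1\supset\ldots$ of $\scrL(V_+,V_-^*)$ are $\calA$-bimodules, $A\in\calB_0$, and
 $$[\calA,\calB_k]\subset\calB_{k+1},\qquad \|B\|_\mu\preceq\mu^{-\delta}\quad\text{for }B\in\calB_1.$$

\item[(A3)] We are given a set of unitary groups $U_t$ on $H$, called flows, which are strongly continuous on $H$ and on $V_\pm$. For $B\in\calB_k$ the function $U_tBU_{-t}$ is differentiable in norm, and its derivative $\partial B$ at $t=0$ lies in $\calB_k$. The same holds for $\calA$, in the operator norms of $H$ and of $V_\pm$.

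\item[(A4)] We are given sets $\calK_\pm$ of potential operators. Each $K\in\calK_\pm$ is a bounded map $\calS^0\to V_\pm^*$, on a scale that may depend on $K$. For every flow there is a $\Phi$ of order $1$ such that, for $u\in\calS^1$, the function $U_tKu$ has the derivative $(\partial K)u:=K\Phi u$ at $t=0$. Moreover, $\|K\|_\mu\preceq\mu^{-\delta}$ for $K\in\calK_+$. For every $l$ there is a $k$ such that each $B\in\calB_k$ can be written as
\begin{equation}\label{eq:factor}
 B=K_-QK_+^*,\qquad K_\pm\in\calK_\pm,\quad Q:(\calS^l_+)^*\to\calS_-^l\ \text{ of trace class}.
\end{equation}
\end{itemize}

In the applications $\calA$ consists of functions and $\calB_k$ of operators of order $m-k$. Formula \eqref{eq:factor} then says that operators of very low order have fairly smooth kernels. A last assumption follows in Section \ref{sec:euler}.

\subsection{Chains}

\begin{definition}
A chain is a product $W=RL_1R\cdots L_NR:V_-^*\to V_+$, $N\ge0$. Each factor $L_j$ is either an element of some $\calB_k$, and is given the weight $k$, or has the form $\lambda f$ with $f\in\calA$, and is given the weight $0$. The weight of $W$ is the sum of these weights, and $\#W$ is the number of factors of positive weight. We denote by $\calW_g$ the span of the chains of weight at least $g$.
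\end{definition}

When we take traces, \emph{all chains are understood to contain at least $N_0-1$ factors of the form $\lambda f$}. None of the operations below removes such a factor. Given $K_\pm\in\calK_\pm$, we write $\spk{W}=K_+^*WK_-$.

\begin{lemma}\label{lem:chains}
\begin{itemize}
\item[a$)$] $\calW_g$ is preserved by $\theta$, by every $\partial$, and by left multiplication with $\calA$. Moreover, $[\calA,\calW_g]\subset\calW_{g+1}$.
\item[b$)$] For a chain $W$ we have $\|\spk{W}\|\preceq\mu^{-\delta-\delta\#W}$, and the trace norm of $W$ in $H$ is $O(\mu^{mN_0-\delta\#W})$.
\item[c$)$] $\Tr\partial X=0$ for $X\in\calW_0$.
\end{itemize}
\end{lemma}
\begin{proof}
a) Use the product rule and the identities
\begin{gather*}
 \theta R=mR\lambda R,\qquad \partial R=-R(\partial A)R,\\
 [f,R]=-R[f,A]R,\qquad fR=R(Af)R-R(\lambda f)R.
\end{gather*}

b) All factors are bounded in $\|\cdot\|_\mu$, so $\|W\|_\mu\preceq\mu^{-\delta\#W}$. This gives the first estimate. For the second, cut $W$ at $N_0-1$ factors $\lambda f$ into $N_0$ pieces. Each piece maps $H$ to $V_+$, so (A1) and H\"older's inequality apply.

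c) We have $U_tXU_{-t}-X=\int_0^tU_\tau(\partial X)U_{-\tau}\,d\tau$, and the integrand is continuous in trace norm. Taking traces gives $0=t\Tr\partial X$.
\end{proof}

\subsection{Euler systems}\label{sec:euler}

On $\rz^n$ the dilation about a point $w$ is generated by the vector field $w'\cdot\partial_{w'}-\sum_jw_j\partial_{w'_j}$. It is a combination of finitely many fixed vector fields whose coefficients are functions of the centre $w$. We now formalize this observation.

Fix ideals $\calA=I_0,I_1,\ldots,I_{d+1}=0$ of $\calA$ and integers $0\le q_1<\ldots<q_{d+1}=n$. One should think of $I_i$ as the functions vanishing on all strata of dimension at most $q_i$. Assume that each potential operator $K$ comes with operators $E_1,\ldots,E_{d+1}$ of order $0$ on its scale, each of which is annihilated by a non-zero polynomial.

\begin{definition}\label{def:euler}
An Euler system of level $i$ and strength $s\in\calA$ is a finite family of elements $f_j\in\calA$ and flows, with derivations $\partial_j$, such that $\calD=\sum_jf_j\partial_j$ has the following properties$:$
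\begin{itemize}
\item[(E1)] $\calD\calA\subset I_i$, \ $(\calD-s)I_i\subset I_i^2$, \ and \ $\sum_j\partial_jf_j+q_is\in I_i$.
\item[(E2)] $(\calD+(m-k)s)\calB_k\subset I_i\calB_k+\calB_{k+1}$ for every $k$.
\item[(E3)] For $K\in\calK_\pm$, the operator $\calD K-sKE_i$ is a finite sum of terms $hK\Phi$ with $h\in I_i$ and $\Phi$ of order $1$.
\end{itemize}
\end{definition}

The strength is needed because dilations about a stratum must be slowed down near the smaller strata.

\begin{lemma}\label{lem:ideal}
The strengths of the Euler systems of level $i$ form an ideal of $\calA$ that contains $I_i$.
\end{lemma}
\begin{proof}
Taking the union of two systems adds their strengths. Replacing all $f_j$ by $hf_j$ multiplies the strength by $h$, because $\sum\partial_j(hf_j)=h\sum\partial_jf_j+\calD h$ and $\calD h\in I_i$. The empty system has every strength $s\in I_i$.
\end{proof}

Our last assumption is:
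\begin{itemize}
\item[(A5)] There is a $c\in\nz$ such that, for $1\le i\le d+1$, every $s\in I_{i-1}^c$ is the strength of an Euler system of level $i$.
\end{itemize}
We denote by $\calN$ the additive semigroup generated by the numbers
\begin{equation}\label{eq:generators}
 m-q_i+\alpha_-+\overline{\alpha}_++j,\qquad 1\le i\le d+1,\quad j\in\nz_0,
\end{equation}
where $\alpha_\pm$ is an eigenvalue of the operator $E_i$ of some $K\in\calK_\pm$.

\section{Asymptotic expansions of chains}\label{sec:expansion}

\subsection{A functional equation}

\begin{lemma}\label{lem:euler}
For an Euler system of level $i$ and strength $s$, and a chain $W$ of weight $g$,
 $$\calD W-s(\theta+m+g)W\in I_i\calW_g+\calW_{g+1}.$$
\end{lemma}
\begin{proof}
We calculate modulo the space on the right. By Lemma \ref{lem:chains}, elements of $\calA$ may then be moved freely along the chain. Hence $\calD$ obeys the product rule, and a chain may be dropped once one of its factors is multiplied by an element of $I_i$. By (E2) and $RAR=R+R\lambda R$, the derivative of a resolvent contributes
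 $$-R(\calD A)R\equiv ms\,RAR=s(m+\theta)R.$$
A factor $L\in\calB_k$ contributes $s(k-m)L=s(\theta+k-m)L$. A factor $L=\lambda f$ contributes $\lambda\calD f\equiv0=s(\theta-m)L$. There is one more resolvent than there are factors $L_j$, so the contributions add up to $s(\theta+m+g)W$.
\end{proof}

Put
 $$\calX_i(\nu,g)=I_{i-1}^\nu\sum_{e=0}^gI_i^e\,\calW_{g-e},\qquad \nu,g\in\nz_0,$$
where the zeroth power of an ideal is $\calA$. These spaces are preserved by $\theta$. The next result raises $g$ by one at the price of lowering $\nu$ by a fixed amount.

\begin{proposition}\label{prop:step}
Let $X\in\calX_i(\nu+c+1,g)$ and $\vartheta=\theta+m-q_i+g$.
\begin{itemize}
\item[a$)$] $\vartheta\Tr X=\Tr X'$ for some $X'\in\calX_i(\nu,g+1)$.
\item[b$)$] Let $K_\pm\in\calK_\pm$, with associated operators $E_i^\pm$. There is a non-zero polynomial $P$, depending only on $E_i^\pm$, such that $P(\vartheta)\spk{X}$ is a finite sum of terms $\Phi_+^*\spk{X'}\Phi_-$ with $X'\in\calX_i(\nu,g+1)$ and $\Phi_\pm$ of order $1$. Its zeros have the form $-\alpha_--\overline{\alpha}_+$ with eigenvalues $\alpha_\pm$ of $E^\pm_i$.
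\end{itemize}
\end{proposition}
\begin{proof}
Write $\calX'=\calX_i(\nu,g+1)$. We may assume that $X=sY$ and $Y=h'hW$, where $s\in I_{i-1}^c$, $h'\in I_{i-1}^{\nu+1}$, $h\in I_i^e$, and $W$ is a chain of weight $g-e$; for larger weights $X$ already lies in $\calX'$. Choose an Euler system of level $i$ and strength $s$. By (E1) and the product rule,
 $$\calD h'\in I_{i-1}^\nu I_i,\qquad \calD h-esh\in I_i^{e+1}.$$
With Lemma \ref{lem:euler} and the last part of (E1) we find
\begin{equation}\label{eq:divergence}
 \sum_j\partial_j(f_jY)=\Big(\sum_j\partial_jf_j\Big)Y+\calD Y\equiv\vartheta X\mod\calX'.
\end{equation}
Part a) now follows from Lemma \ref{lem:chains}.c).

For b), differentiate $K_+^*U_tf_jYU_{-t}K_-=(U_{-t}K_+)^*f_jY\,U_{-t}K_-$ along the $j$-th flow and sum over $j$. As an identity of operators $\calS^1_-\to(\calS^1_+)^*$ this gives
 $$\sum_j\spk{\partial_j(f_jY)}=-(\calD K_+)^*YK_--K_+^*Y\,\calD K_--\sum_jK_+^*[f_j,Y]\,\partial_jK_-.$$
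Both $[\calA,Y]$ and $I_iY$ lie in $\calX'$. Let $\mathcal{E}$ be the map $F\mapsto-(E_i^+)^*F-FE_i^-$. Then (E3) and \eqref{eq:divergence} show that $(\vartheta-\mathcal{E})\spk{X}$ is a sum of the required kind. Such sums are preserved by the commuting maps $\vartheta$ and $\mathcal{E}$. Being a sum of two commuting maps that satisfy polynomial equations, $\mathcal{E}$ is annihilated by a polynomial $P$ with zeros as stated. It remains to note that $P(\vartheta)=P(\vartheta)-P(\mathcal{E})$ is divisible by $\vartheta-\mathcal{E}$.
\end{proof}

\begin{corollary}\label{cor:functional}
Let $G\in\nz$.
\begin{itemize}
\item[a$)$] There are numbers $J_i$ such that, for every $W\in\calW_0$,
 $$\prod_{i=1}^{d+1}\prod_{g=0}^{J_i-1}(\theta+m-q_i+g)\,\Tr W=\Tr W'\quad\text{with some }W'\in\calW_G.$$
\item[b$)$] There is an $r$ with the following property. For all $K_\pm\in\calK_\pm$ and $W\in\calW_0$ there is a non-zero polynomial $P$ with zeros in $-\calN$ such that $P(\theta)\spk{W}$ is a finite sum of terms $\Phi_+^*\spk{W'}\Phi_-$ with $W'\in\calW_G$ and $\Phi_\pm$ of order $r$.
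\end{itemize}
\end{corollary}
\begin{proof}
Put $\nu_{d+1}=1$ and, going downwards, $J_i=\nu_i+G$ and $\nu_{i-1}=(c+1)J_i$. Applying Proposition \ref{prop:step} for $g=0,\ldots,J_i-1$ leads from $I_{i-1}^{\nu_{i-1}}\calW_0=\calX_i(\nu_{i-1},0)$ to
 $$\calX_i(0,J_i)\subset I_i^{\nu_i}\calW_0+\calW_G.$$
Do this for $i=1,\ldots,d+1$ in turn. We may start with $W$ since $1\in I_0$. Terms in $\calW_G$ stay there under $\theta$, and no others remain at the end since $I_{d+1}=0$. In b) we can take $r=J_1+\ldots+J_{d+1}$.
\end{proof}

It is essential below that $r$ depends on $G$ only.

\subsection{Complete expansions}

\begin{definition}\label{def:expansion}
A Banach space valued function $F(\lambda)$, $\lambda\in\Sigma$, $\mu\ge\mu_0$, has an expansion of order $T$ with exponents in $Z\subset\cz$ if
 $$F(\lambda)=\sum F_{zk}(\lambda/|\lambda|)\,\mu^z\log^k\mu+O(\mu^{-T})$$
with a finite sum over $(z,k)\in Z\times\nz_0$ and bounded functions $F_{zk}$. The expansion is complete if this holds for every $T$.
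\end{definition}

\begin{theorem}\label{thm:abstract}
Let $\Sigma$ be of minimal growth for $A$ and assume {\rm(A1)--(A5)}.
\begin{itemize}
\item[a$)$] For every $T$ there is an $l$ such that, for all $K_\pm\in\calK_\pm$ and $W\in\calW_0$, the function $\spk{W}$ has an expansion of order $T$ in $\scrL(\calS_-^l,(\calS_+^l)^*)$ with exponents in $-\calN$.
\item[b$)$] For $W\in\calW_0$, the function $\mu^m\Tr W$ has a complete expansion with exponents in $(n-\nz_0)\cup(-\calN)$. At an exponent $z\notin-\calN$ the power of $\log\mu$ is at most the number of $i\le d$ with $q_i\ge z$.
\end{itemize}
\end{theorem}
\begin{proof}
We use the following alternative. A chain $W'$ of weight at least $kJ$ either satisfies $\#W'\ge J$ or contains a factor $B\in\calB_k$.

a) For $T=\delta$ the claim holds by Lemma \ref{lem:chains}.b). Suppose it holds for some $T\ge\delta$, with the number $l$. Choose $k$ for this $l$ according to (A4), choose $J\ge T/\delta$, and apply Corollary \ref{cor:functional}.b) with $G=kJ$. Let $W'$ be a chain of weight at least $G$. If $\#W'\ge J$, then $\spk{W'}=O(\mu^{-T-\delta})$. Otherwise $W'=W_1BW_2$ with chains $W_1,W_2$ and $B=\widetilde K_-Q\widetilde K_+^*$ as in \eqref{eq:factor}. Then
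 $$\spk{W'}=(K_+^*W_1\widetilde K_-)\,Q\,(\widetilde K_+^*W_2K_-).$$
Both brackets have expansions of order $T$ and are $O(\mu^{-\delta})$. Hence the product has an expansion of order $T+\delta$, with exponents in $-(\calN+\calN)\subset-\calN$. Thus $P(\theta)\spk{W}$ has an expansion of order $T+\delta$ in $\scrL(\calS_-^{l+r},(\calS_+^{l+r})^*)$. By Lemma \ref{lem:ode} the claim holds for $T+\delta/2$, with the number $l+r$. This proves a) by induction.

b) Given $T$, choose $l$ by a), then $k$ by (A4), and $J$ with $\delta J\ge T+mN_0$. Apply Corollary \ref{cor:functional}.a) with $G=kJ$, and let $W'$ be a chain of weight at least $G$. If $\#W'\ge J$, then $\Tr W'=O(\mu^{-T})$. Otherwise $W'=W_1K_-QK_+^*W_2$ and
 $$\Tr W'=\lambda^{-1}\Tr\big(Q\spk{W_2\lambda W_1}\big).$$
By a), this has an expansion of order $T$ with exponents in $-m-\calN$. Now apply Lemma \ref{lem:ode}. The zeros of the polynomial in Corollary \ref{cor:functional}.a) have the form $z-m$ with integers $z\le n$, and their multiplicity is at most the number of $i\le d+1$ with $q_i\ge z$.
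\end{proof}

\section{The edge calculus on a stratified space}\label{sec:edge}

\subsection{Iterated fibration structures}

Let $M$ be a compact $n$-dimensional manifold with corners with an iterated fibration structure. These are the resolutions of compact smoothly stratified spaces; see \cite[Section 2]{ALMP} and \cite[Section 1.1]{AGR}. We use the following description.

The boundary is $S_1\cup\ldots\cup S_d$, where $S_i$ is a disjoint union of boundary hypersurfaces. There are fibre bundles $\pi_i:S_i\to Y_i$ over compact manifolds with corners of dimensions $q_1<\ldots<q_d<n$. For $i<j$ the map $\pi_i$ factors through $\pi_j$ on $S_i\cap S_j$. Each $S_i$ has a defining function $x_i$ that is constant on the fibres of $\pi_j$ for all $j>i$. We put $\rho=x_1\cdots x_d$ and $q_{d+1}=n$.

Every point of $Y_i$ has a coordinate neighborhood $U$, possibly with corners, such that a neighborhood of $\pi_i^{-1}(U)$ is a product
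 $$U\times[0,\eps)\times Z\ni(y,x,z),$$
with $Z$ compact and again carrying an iterated fibration structure. Here $S_i=\{x=0\}$ and $\pi_i=y$. The $S_j$ with $j<i$ are the faces over $\partial U$. For $j>i$, the map $\pi_j$ is the product of the identity in $(y,x)$ and a boundary fibration of $Z$. We call this a chart of level $i$. A chart of level $d+1$ is an ordinary coordinate chart $y$ of $M$, with no variables $x,z$.

The stratified space $\widehat M$ is obtained by collapsing the fibres. Its strata are the interiors of $M$ and of the $Y_i$. For $d=1$ it is a manifold with edge $Y_1$.

Operators act on half-densities with values in a Hermitian vector bundle with unitary connection, which we suppress from the notation. Let $H$ be the corresponding $L^2$-space. The edge vector fields are those tangent to the fibres of all $\pi_i$. They define the edge Sobolev spaces $H^\sigma_e$, and we put
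 $$\calH^\sigma=\rho^\sigma H^\sigma_e,\qquad V_\pm=\calH^{\gamma_\pm}.$$
The norm of $\calH^\sigma$ is written $|\cdot|_\sigma$. The choice $\gamma_+=m$ gives the minimal domain $\rho^mH^m_e$, while $\gamma_\pm=m/2$ corresponds to operators defined by forms.

\subsection{The operators}\label{sec:operators}

Points of $M\times M$ are written $(w,w')$. The edge double space $M^2_e$ is obtained from $M\times M$ by blowing up the fibre diagonals $S_i\times_{Y_i}S_i$ in the order $i=1,\ldots,d$; see \cite{Mazz} for $d=1$ and \cite{AGR} in general. It has front faces $F_i$, left faces, and right faces. Their defining functions $\varrho_i$, $\ell_i$, $\ell_i'$ can be chosen such that
 $$x_i(w)=\varrho_i\ell_i,\qquad x_i(w')=\varrho_i\ell_i'.$$
A smooth positive density on $M\times M$ lifts to $\prod\varrho_i^{q_i+1}$ times a smooth positive density, and both projections to $M$ are b-fibrations. The lifted diagonal is transversal to the front faces and meets no other face. For $j>i$, the face $F_j$ does not meet $\{\ell_i=0\}$, since in a chart of level $i$ the $j$-th fibre diagonal lies in $\{y=y',\,x=x'\}$. Over a chart of level $i$ with $\partial U=\emptyset$, the space $M^2_e$ has polar coordinates
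\begin{equation}\label{eq:polar}
 (y,r,\omega),\qquad r=|(x,x',y'-y)|,
\end{equation}
where $\omega$ runs through the fibre of $F_i$.

Fix non-empty index sets $\mathfrak a_i,\mathfrak b_i\subset\cz\times\nz_0$ in the sense of \cite{Melr}; a pair $(a,k)$ stands for a term $x^a\log^kx$. We require
\begin{equation}\label{eq:weights}
 \re a>-\gamma_--\tfrac12\ \text{ for }(a,k)\in\mathfrak a_i,\qquad
 \re b>-\gamma_+-\tfrac12\ \text{ for }(b,k)\in\mathfrak b_i.
\end{equation}
This is the condition under which the operators below map $V_+$ to $V_-^*$.

\begin{definition}\label{def:calculus}
$\Psi^t$ consists of the operators whose kernel, relative to a smooth positive half-density on $M\times M$, has the form
 $$\prod_{i=1}^d\varrho_i^{-t-q_i-1}\cdot\kappa,\qquad\kappa=\kappa_0+\kappa_1.$$
Here $\kappa_0$ is a classical pseudodifferential kernel of order $t$ at the lifted diagonal, supported near it and smooth up to the front faces. The function $\kappa_1$ is polyhomogeneous on $M_e^2$, smooth up to the front faces, with index sets $\mathfrak a_i$ at $\{\ell_i=0\}$ and $\mathfrak b_i$ at $\{\ell_i'=0\}$. Further, $\calG$ consists of the operators whose kernel is polyhomogeneous on $M\times M$ with the same index sets. We put
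 $$\calB_k=\Psi^{m-k}+\calG.$$
\end{definition}

Thus $\calB_0$ contains $\rho^{-m}$ times the classical operators of order $m$ in the small edge calculus. The terms $\kappa_1$ and $\calG$ play the role of the smoothing Mellin and Green operators with discrete asymptotics of \cite{Schu}.

Let $\calA$ be the algebra of real functions in $\scrC^\infty(M)$ that are constant on the fibres of every $\pi_i$. For $i\le d$ let $I_i$ be the ideal of those vanishing on $S_1\cup\ldots\cup S_i$. As flows we take the pull-backs, combined with parallel transport, along the vector fields on $M$ that are tangent to every $S_i$ and project under every $\pi_i$. The corresponding diffeomorphisms map fibres to fibres.

\begin{proposition}\label{prop:axioms}
Conditions {\rm(A1)--(A4)} hold for every $A\in\calB_0$, with any $N_0>n/\gamma_+$ and with the potential operators defined in the proof.
\end{proposition}
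\begin{proof}
(A1) is Lemma \ref{lem:sobolev}.b). Choose $0<\delta\le\min(1,\gamma_+)$ so small that \eqref{eq:weights} remains true with $\gamma_+-\delta$ in place of $\gamma_+$. By Lemma \ref{lem:bounded}, $\calB_0\subset\scrL(V_+,V_-^*)$ and
\begin{equation}\label{eq:gain}
 |\spk{Bu,v}|\preceq|u|_{\gamma_+-\delta}\,|v|_{\gamma_-},\qquad B\in\calB_1.
\end{equation}
Hence $\|B\|_\mu\preceq\mu^{-\delta}$ by Lemma \ref{lem:sobolev}.a). Taking the commutator with $f\in\calA$ multiplies the kernel by $f(w)-f(w')$. This function vanishes on all front faces and on the diagonal, so $[f,\Psi^t]\subset\Psi^{t-1}$. This proves (A2).

The flows preserve the edge vector fields, and they preserve $\rho$ up to a smooth positive factor. So they act strongly continuously on $\calH^\sigma$. Acting on both factors of $M\times M$, they preserve the diagonal and the fibre diagonals, and therefore lift to $M_e^2$. It follows that $\partial$ preserves $\calA$, $\Psi^t$, and $\calG$. The identity $U_tBU_{-t}-B=\int_0^tU_\tau(\partial B)U_{-\tau}\,d\tau$ holds on test functions. Applied to $B$ and to $\partial B$, it gives differentiability in norm. This proves (A3).

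Let $\mathfrak e$ be a finite set of monomials $e=\prod x_i^{a_i}\log^{k_i}x_i$ with $(a_i,k_i)\in\mathfrak a_i$, closed under lowering the $k_i$. With the ordinary Sobolev spaces of $M$, put
 $$\calS^l=H^{l+n}(M)^{\mathfrak e}\subset\scrC^l(M)^{\mathfrak e},\qquad K(u_e)_{e\in\mathfrak e}=\sum_{e}e\,u_e.$$
These operators form $\calK_-$. Define $\calK_+$ in the same way with the complex conjugates of the $\mathfrak b_i$. By \eqref{eq:weights} they map to $\rho^{-\gamma_-}H\subset V_-^*$ and to $\rho^{\delta-\gamma_+}H\subset V_+^*$, respectively, and the latter gives $\|K\|_\mu\preceq\mu^{-\delta}$. If a vector field $X$ is tangent to the boundary, then $Xx_i/x_i$ is smooth. Hence $\partial K=K\Phi$ with a first order differential operator $\Phi$.

It remains to prove \eqref{eq:factor}. Let $L\in\nz$ and $B\in\Psi^{m-k}$. The function $\kappa_1$ is a finite sum of $\scrC^L$-functions on $M^2_e$ times monomials in the $\ell_i$, $\ell_i'$ and their logarithms. Which monomials are needed depends only on $L$ and the index sets. For large $k$ the same is true of $\kappa_0$. Substitute $\ell_i=x_i(w)/\varrho_i$ and $\ell_i'=x_i(w')/\varrho_i$. The kernel of $B$ then becomes a finite sum
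\begin{equation}\label{eq:separate}
 \sum e(w)\,Q_{ee'}(w,w')\,\overline{e'(w')}.
\end{equation}
Each $Q_{ee'}$ is a sum of $\scrC^L$-functions on $M_e^2$ times products $\prod\varrho_i^{z_i}\log^{j_i}\varrho_i$ with $\re z_i\ge k-C_L$. A smooth vector field on $M\times M$ lifts to $(\varrho_1\cdots\varrho_d)^{-1}$ times a smooth one. Hence $Q_{ee'}\in\scrC^L(M\times M)$ if $k$ is large in terms of $L$. Kernels from $\calG$ have the form \eqref{eq:separate} for every $L$. Finally, if $L$ is large in terms of $l$, a $\scrC^L$-kernel defines a trace class operator $H^{l+n}(M)^*\to H^{l+n}(M)$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $B\in\Psi^t$ and $i\le d$. If $\kappa$ vanishes on $F_1,\ldots,F_i$, then $B\in I_i\Psi^t+\Psi^{t-1}$.
\end{lemma}
\begin{proof}
Choose $\chi\in\scrC^\infty(M^2_e)$ equal to $1$ near the diagonal and near all $F_j$ with $j>i$, and equal to $0$ near $\{\ell_1\cdots\ell_i=0\}$. Then $(1-\chi)\kappa$ has no diagonal singularity and vanishes on all front faces, so it defines an element of $\Psi^{t-1}$. On the support of $\chi$, the product $\varrho_1\cdots\varrho_i$ is a smooth multiple of $(x_1\cdots x_i)(w)$, and $x_1\cdots x_i\in I_i$.
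\end{proof}

\subsection{Euler systems for the strata}\label{sec:edge-euler}

Let $\eta\in I_{i-1}$ have compact support in a chart of level $i$, and write $q=q_i$. Consider the following functions $f_j$ and vector fields $X_j$:
\begin{equation}\label{eq:system}
\begin{aligned}
 f_0&=\eta,& X_0&=\eta\,(x\partial_x+y\cdot\partial_y),\\
 f_j&=-\eta y_j,\qquad& X_j&=\eta\,\partial_{y_j}\qquad(1\le j\le q).
\end{aligned}
\end{equation}
For $i=d+1$ all terms containing $x$ are to be omitted. The $X_j$ vanish on $S_1,\ldots,S_{i-1}$ and project under the remaining fibrations, so they generate flows. Likewise $f_j\in\calA$. The point of this choice is that
\begin{equation}\label{eq:dilation}
 \sum_jf_j(w)X_j(w')=\eta(w)\eta(w')\big(x'\partial_{x'}+(y'-y)\cdot\partial_{y'}\big).
\end{equation}
For a potential operator and $i\le d$, let $E_i$ be the constant matrix by which $x_i\partial_{x_i}+(q_i+1)/2$ acts formally on the monomials $e$. Let $E_{d+1}=n/2$.

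\begin{proposition}\label{prop:edge-euler}
The family \eqref{eq:system} is an Euler system of level $i$ and strength $\eta^2$. Condition {\rm(A5)} holds with $c=2$.
\end{proposition}
\begin{proof}
Let first $i\le d$, and note that $\eta x\in I_i$.

(E1) On functions, $\calD=\eta^2x\partial_x$, which maps $\calA$ to $I_i$. If $h=xh_1\in I_i$, then
 $$(\calD-\eta^2)h=(\eta x)(\eta x\,\partial_xh_1)\in I_i^2.$$
Moreover, $\sum X_jf_j+q\eta^2=\eta x\,\partial_x\eta\in I_i$.

(E3) Let $L_j$ generate the action of the $j$-th flow on half-densities. Up to the connection term, $L_j=X_j+\frac12\operatorname{div}X_j$. Therefore
 $$\sum_jf_jL_j=\eta^2\Big(x\partial_x+\frac{q+1}2\Big)+\eta x\cdot(\text{a smooth endomorphism}).$$
The functions $x\partial_xx_i/x_i-1$ and $x\partial_xx_j/x_j$, $j\ne i$, are smooth multiples of $x$. Hence $\calD K=\eta^2KE_i+\eta xK\Phi$ with $\Phi$ of order $1$.

(E2) Since $\calG\subset\calB_{k+1}$, it suffices to consider $B\in\Psi^t$, $t=m-k$. Put $B'=(\calD+t\eta^2)B\in\Psi^t$, with corresponding $\kappa'$. The kernel of $B'$ contains the factor $\eta(w)$, so $\kappa'$ vanishes on $F_1,\ldots,F_{i-1}$. On kernels, $\calD$ acts as $\calZ=\sum f_j(w)(L_j+L_j')$, where $L_j'$ acts in $w'$. By \eqref{eq:dilation}, the vector field part of $\calZ$ is
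 $$\eta(w)^2x\partial_x+\eta(w)\eta(w')\big(x'\partial_{x'}+(y'-y)\cdot\partial_{y'}\big).$$
On $F_i$ we have $\eta(w')=\eta(w)$, and each of the two half-density factors contributes $\eta(w)^2(q+1)/2$ there. In the coordinates \eqref{eq:polar}, away from the other faces, it follows that
 $$\calZ=\eta(w)^2(r\partial_r+q+1)+r\calZ_1,$$
where $\calZ_1$ is a first order operator in $r\partial_r$ and $\partial_\omega$ with smooth coefficients. The kernel of $B$ is $r^{-t-q-1}$ times a distribution that is smooth in $r$. So the leading term at $r=0$ cancels in $B'$. Thus $\kappa'$ vanishes on the interior of $F_i$, and hence on $F_i$. Lemma \ref{lem:split} gives (E2).

Now let $i=d+1$. Then $\calD=0$ on $\calA$, $\sum X_jf_j=-n\eta^2$, and $\calD K=\frac n2\eta^2K$. As before $\kappa'$ vanishes on $F_1,\ldots,F_d$. If $B$ has the principal symbol $\beta$, its derivative along a vector field $X$ has the principal symbol
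\begin{equation}\label{eq:hamilton}
 X\cdot\partial_w\beta-\partial_w(X\cdot\xi)\cdot\partial_\xi\beta.
\end{equation}
By \eqref{eq:dilation}, the principal symbol of $\calD B$ is $-\eta^2\xi\cdot\partial_\xi\beta=-t\eta^2\beta$. Hence $B'\in\Psi^{t-1}$.

To prove (A5), choose finitely many functions $\chi_\alpha(y,x)$, supported in charts of level $i$, with $\sum\chi_\alpha^2=1$ on $S_i$ (on $M$ if $i=d+1$). For $h\in I_{i-1}$ we have $\chi_\alpha h\in I_{i-1}$ and $h^2-\sum(\chi_\alpha h)^2\in I_i$. By Lemma \ref{lem:ideal}, $h^2$ is a strength. By polarization, so is every element of $I_{i-1}^2$.
\end{proof}

\section{Ellipticity and minimal growth}\label{sec:elliptic}

\subsection{Model operators}

Let $A\in\calB_0$ and $p\in\widehat M$. Suppose first that $p$ is an interior point of $Y_i$, and choose a chart of level $i$ with $y(p)=0$. The tangent cone at $p$ is $\Gamma_p=\rz^{q_i}\times[0,\infty)\times Z$. In the coordinates \eqref{eq:polar}, the kernel of $A$ is $r^{-m-q_i-1}k(y,r,\omega)$ modulo $\calG$, with $k$ smooth in $(y,r)$. The model operator $A_p$ is the operator on $\Gamma_p$ with kernel
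 $$r^{-m-q_i-1}k(0,0,\omega).$$
It is translation invariant in $y$ and homogeneous of degree $m$ under the unitary dilations in $(y,x)$. For $d=1$, Fourier transformation in $y$ turns it into the principal edge symbol of $A$ at $p$. We define $|\cdot|_\sigma$ on $\Gamma_p$ with the weight $x\rho_Z$ and a dilation invariant edge metric, so that it is homogeneous of degree $\sigma$. Here $\rho_Z$ is the function $\rho$ of $Z$.

If $p$ is an interior point of $M$, let $\Gamma_p=\rz^n$ and $|u|_\sigma=\||D|^\sigma u\|$, and let $A_p$ be the Fourier multiplier given by the principal symbol of $A$ at $p$.

In both cases $V_\pm(\Gamma_p)$ is the completion of the test functions in the norm $\|u\|_\mu=|u|_{\gamma_\pm}+\mu^{\gamma_\pm}\|u\|$. For functions supported in a fixed compact part of the chart, the norms on $M$ and on $\Gamma_p$ are equivalent, uniformly for $\mu\ge1$, and the same holds for the dual norms. After cutting off on both sides, $A_p$ belongs to $\calB_0$. By homogeneity, $A_p:V_+(\Gamma_p)\to V_-(\Gamma_p)^*$ is therefore bounded.

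\begin{definition}
$A$ is elliptic with respect to $\Sigma$ if $A_p-\lambda:V_+(\Gamma_p)\to V_-(\Gamma_p)^*$ is invertible for all $p\in\widehat M$ and all $0\ne\lambda\in\Sigma$.
\end{definition}

At interior points this says that the principal symbol has no eigenvalue in $\Sigma$ for $\xi\ne0$.

\begin{lemma}\label{lem:freeze}
Let $p\in\widehat M$ and $\eps>0$. There is a neighborhood $O$ of $p$ such that the following holds for all $\varphi,\psi\in\calA$ supported in $O$ with $0\le\psi\le1$ and $\psi\varphi=\varphi$.
\begin{itemize}
\item[a$)$] For large $\mu$ and $u$ supported in $O$, we have $\|\psi(A-A_p)u\|_\mu\le\eps\|u\|_\mu$.
\item[b$)$] $\|(1-\psi)A_p\varphi\|_\mu\preceq\mu^{-\delta}$ on $\Gamma_p$.
\end{itemize}
Both statements also hold for the adjoints $A^*$ and $A_p^*$.
\end{lemma}
\begin{proof}
Scale the chart so that it contains $\{|(y,x)|\le8\}$. Let $\chi(y,x)$ be $1$ for $|(y,x)|\le1$ and $0$ for $|(y,x)|\ge2$, and put $\chi_j=\chi(2^{-j}\,\cdot)$. We take $O\subset\{|(y,x)|<1/4\}$.

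a) Taylor's formula for $k(y,r,\omega)$ in $(y,r)$ and Lemma \ref{lem:split} give
 $$\chi(A-A_p)\chi=\sum_jh_jB_j+B',\qquad B_j\in\calB_0,\quad B'\in\calB_1,$$
with finitely many $h_j\in\calA$ vanishing at $p$. At an interior point the same follows from Taylor's formula for the principal symbol. By Lemma \ref{lem:sobolev}.c),
 $$\limsup_{\mu\to\infty}\|\psi\chi(A-A_p)\chi\|_\mu\le C\sum_j\sup_O|h_j|$$
with $C$ independent of $O$ and $\psi$. The right-hand side is small if $O$ is small. Modulo $\calB_1$, the factor $\psi$ may also be put on the right, which gives the statement for the adjoints.

b) At an interior point the kernel of $(1-\psi)A_p\varphi$ is $O(|w|^{-n-m})$ for large $w$, and its cut-off belongs to $\calB_1$; this gives the claim. At other points write
 $$(1-\psi)A_p\varphi=(\chi-\psi)A_p\varphi+\sum_{j\ge0}C_j\varphi,\qquad C_j=(\chi_{j+1}-\chi_j)A_p\chi_{j-2}.$$
If $f,f'\in\calA$ and $ff'=0$, then $fBf'=f[B,f']\in\calB_1$ for $B\in\calB_0$. So the first term and $C_0$ belong to $\calB_1$. Since $C_j$ is $2^{-jm}$ times a dilate of $C_0$, estimate \eqref{eq:gain} gives
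 $$|\spk{C_ju,v}|\preceq2^{-j\delta}|u|_{\gamma_+-\delta}\,|v|_{\gamma_-}$$
uniformly in $j$. Sum over $j$ and use Lemma \ref{lem:sobolev}.a). The operator $\varphi A_p(1-\psi)$ is treated in the same way.
\end{proof}

\subsection{Invertibility for large parameter}

\begin{theorem}\label{thm:elliptic}
A closed sector $\Sigma$ is of minimal growth for $A\in\calB_0$ if and only if $A$ is elliptic with respect to $\Sigma$.
\end{theorem}
\begin{proof}
Let $A$ be elliptic and $p\in\widehat M$. By compactness of $\Sigma\cap\{|\lambda|=1\}$ and homogeneity, $\|(A_p-\lambda)^{-1}\|_\mu\le C_p$ for all $0\ne\lambda\in\Sigma$. Take $O,\varphi,\psi$ as in Lemma \ref{lem:freeze}, with $\eps$ small compared to $1/C_p$. For $u\in V_+$,
 $$(A_p-\lambda)\varphi u=\varphi(A-\lambda)u+\psi[A,\varphi]u+\psi(A_p-A)\varphi u+(1-\psi)A_p\varphi u.$$
The third term can be absorbed, and for large $\mu$ we get
 $$\|\varphi u\|_\mu\preceq\|(A-\lambda)u\|_\mu+\mu^{-\delta}\|u\|_\mu.$$
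By compactness there is a finite partition of unity consisting of such functions $\varphi$. Hence $\|u\|_\mu\preceq\|(A-\lambda)u\|_\mu$ for large $\lambda\in\Sigma$. The same argument applies to $A^*-\overline\lambda$. Thus $A-\lambda$ is invertible with $\|R\|_\mu\preceq1$.

Conversely, let $\Sigma$ be of minimal growth. Take $\eps$ small and $\psi$ as in Lemma \ref{lem:freeze}, equal to $1$ near $p$. If $\psi u=u$, then
 $$(A-\lambda)u=\psi(A_p-\lambda)u+\psi(A-A_p)u+[A,\psi]u.$$
For large $\mu$ the last two terms can be absorbed, so that $\|u\|_\mu\preceq\|(A_p-\lambda)u\|_\mu$. This inequality is invariant under simultaneous dilation of $u$ and $\lambda$. Hence it holds for all test functions $u$ on $\Gamma_p$ and all $0\ne\lambda\in\Sigma$. The same is true for the adjoint, and $A_p-\lambda$ is invertible.
\end{proof}

\section{Resolvent trace, heat trace and $\zeta$-function}\label{sec:traces}

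By \eqref{eq:generators} and Section \ref{sec:edge-euler}, the semigroup $\calN$ is now generated by the numbers
\begin{equation}\label{eq:N}
 m+j\quad\text{and}\quad m+1+a+b+j,\qquad j\in\nz_0,
\end{equation}
where $a$ and $b$ are exponents of $\mathfrak a_i$ and $\mathfrak b_i$ for the same $i$. By \eqref{eq:weights} they have positive real part. So $\calN$ has only finitely many elements with real part below any given bound.

\begin{theorem}\label{thm:main}
Let $A\in\calB_0$ be elliptic with respect to $\Sigma$. Let $f\in\calA$ and let $N>n/\gamma_+$ be an integer. Then $(A-\lambda)^{-N}$ is of trace class for large $\lambda\in\Sigma$ and, uniformly in $\Sigma$,
 $$\Tr f(A-\lambda)^{-N}\sim\sum_{z\in(n-\nz_0)\cup(-\calN)}\ \sum_{k=0}^{k_z}
 c_{zk}\Big(\frac{\lambda}{|\lambda|}\Big)\,\mu^{z-mN}\log^k\mu.$$
For $z\notin-\calN$, the number $k_z$ is at most the number of $i\le d$ with $q_i\ge z$. An expansion of the same form holds for $\Tr RBR^N$, $B\in\calB_0$.

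If $u$ and $\overline v$ are polyhomogeneous on $M$ with index sets $\mathfrak a_i$ and $\mathfrak b_i$, respectively, then $\spk{(A-\lambda)^{-1}u,v}$ has a complete expansion with exponents in $-\calN$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:elliptic} and Propositions \ref{prop:axioms} and \ref{prop:edge-euler}, Theorem \ref{thm:abstract} applies with $N_0=N$. Use its part b) for $\lambda^{N-1}fR^N$ and $\lambda^{N-1}RBR^N$. For the last statement use part a): for every $l$ we have $u\in K_-\calS^l_-$ and $v\in K_+\calS^l_+$ with suitable $K_\pm$.
\end{proof}

We also write $A$ for the closed operator in $H$ with domain $\{u\in V_+\mid Au\in H\}$. Its resolvent is the restriction of $R$.

\begin{corollary}\label{cor:heat}
Let $A\in\calB_0$ be elliptic with respect to $\Sigma$, and let $f\in\calA$.
\begin{itemize}
\item[a$)$] If $\Sigma=\{|\arg\lambda|\ge\vartheta\}$ with $\vartheta<\pi/2$, then, as $t\to0^+$,
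 $$\Tr fe^{-tA}\sim\sum_{z\in(n-\nz_0)\cup(-\calN)}\ \sum_{k=0}^{k_z}c'_{zk}\,t^{-z/m}\log^kt.$$
\item[b$)$] If $(-\infty,0]$ lies in $\Sigma$ and in the resolvent set of $A$, then $\Tr fA^{-s}$ extends meromorphically to $\cz$, with poles only at the points $s=z/m$, $z\in(n-\nz_0)\cup(-\calN)$.
\end{itemize}
\end{corollary}
\begin{proof}
a) Let $\mathcal C$ be the boundary of $\Sigma\cap\{|\lambda|\ge1\}$. Integration by parts in the Dunford integral gives, for small $t$ and with a constant $c_N$,
 $$\Tr fe^{-tA}=c_N\,t^{-N}\int_{\mathcal C}e^{-\lambda}\,\Tr f(A-\lambda/t)^{-N}\,d\lambda.$$
Insert the expansion of Theorem \ref{thm:main}.

b) Fix integers $N>N_0>n/\gamma_+$. The trace norm of $(A+\tau)^{-N}$ is $O(\tau^{N_0-N})$ as $\tau\to\infty$. For $N_0<\re s<N$ we therefore have
 $$\Tr fA^{-s}=\frac{\Gamma(N)}{\Gamma(s)\Gamma(N-s)}\int_0^\infty\tau^{N-1-s}\,\Tr f(A+\tau)^{-N}\,d\tau.$$
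The expansion of the integrand continues the right-hand side to $\re s<N$.
\end{proof}

The exponents coming from the Green terms do occur.

\begin{example}
Let $M=[0,1]$, $V_\pm=H^1_0(0,1)$, $A_0=-\partial_x^2$, and $A=A_0+\spk{\,\cdot\,,u}u$ with $u=x^a$, $-\frac32<a<-\frac12$. Then
 $$\Tr\big[(A+\tau)^{-1}-(A_0+\tau)^{-1}\big]=\partial_\tau\log\big(1+\spk{(A_0+\tau)^{-1}u,u}\big).$$
By scaling and monotone convergence, $\mu^{3+2a}\spk{(A_0+\mu^2)^{-1}u,u}$ tends to the corresponding quantity on the half-line with $\mu=1$, which is finite and positive. So the expansion for $A$ has a term of exponent $z=-(3+2a)$ whenever $2a$ is not an integer, in agreement with \eqref{eq:N}.
\end{example}

\section{Dirichlet problems on polytopes}\label{sec:polytope}

Let $\phi_1,\ldots,\phi_J$ be non-constant real affine functions on $\rz^n$. A cell is a set on which the sign ($+$, $-$, or $0$) of every $\phi_j$ is prescribed. By a polytope we mean a bounded open set $\Omega\ne\emptyset$ that is a union of cells. It need not be convex and may have cracks.

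Let $P$ be a matrix of classical pseudodifferential operators of order $m>0$ on $\rz^n$, whose principal symbol has positive definite real part over $\overline\Omega$. Let $V$ be the closure of $\scrC_c^\infty(\Omega)$ in $H^{m/2}(\rz^n)$, and let $P_\Omega$ be the operator in $L^2(\Omega)$ defined by the form $\spk{Pu,v}$ on $V$. Only the kernel of $P$ near $\overline\Omega\times\overline\Omega$ matters, so $P=(-\Delta)^{m/2}$ is included.

\begin{theorem}\label{thm:polytope}
As $t\to0^+$,
 $$\Tr e^{-tP_\Omega}\sim\sum_{j,l\ge0}\ \sum_{k=0}^{k_{jl}}c_{jlk}\,t^{\,l+(j-n)/m}\log^kt.$$
\end{theorem}
\begin{proof}
We apply Theorem \ref{thm:abstract} with $H=L^2(\Omega)$, $V_\pm=V$, and $\gamma_\pm=m/2$. By G\aa rding's inequality, a sector $\{|\arg\lambda|\ge\vartheta\}$ with $\vartheta<\pi/2$ is of minimal growth. Let $\calA$ be the algebra of real polynomials. Let $\calB_k$ consist of the forms on $V$ given by classical pseudodifferential operators of order $m-k$. The flows are those of polynomial vector fields tangent to all hyperplanes $\{\phi_j=0\}$, cut off far from $\Omega$ and acting on half-densities. They preserve every cell, hence $\Omega$ and $V$. The only potential operator is the restriction to $\Omega$, with $\calS^l$ the Sobolev space of order $l$ on a ball containing $\overline\Omega$, and with all $E_i=n/2$. Conditions (A1)--(A4) are then standard properties of pseudodifferential operators, with $\delta=\min(1,m/2)$. It remains to verify (A5).

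A flat is $\rz^n$ or a non-empty intersection of some of the hyperplanes. After adding the coordinate functions to the $\phi_j$, every flat contains flats of all smaller dimensions. Put $d=n$ and $q_i=i-1$. Let $I_i$ be the ideal of polynomials vanishing on all flats of dimension at most $q_i$.

Let $F$ be a flat of dimension $q=q_i$. Choose affine coordinates $(y,x)\in\rz^q\times\rz^{n-q}$ with $F=\{x=0\}$. Let $\eta=\eta_F$ be the product of those $\phi_j$ that do not vanish identically on $F$. Every other flat of dimension at most $q$ lies in a hyperplane not containing $F$. Hence $\eta x_\nu\in I_i$ for each component $x_\nu$ of $x$. Define $f_j$ and $X_j$ by \eqref{eq:system}, reading $x\partial_x$ as $x\cdot\partial_x$. The $X_j$ are tangent to the hyperplanes containing $F$ and vanish on the others.

This is an Euler system of level $i$ and strength $\eta^2$. Indeed, on functions $\calD=\eta^2x\cdot\partial_x$, and $\sum X_jf_j+q\eta^2=\eta\,x\cdot\partial_x\eta$. For $h\in I_i$ the polynomial $x\cdot\partial_xh-h$ vanishes to second order on $F$. This gives (E1). On half-densities,
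 $$\sum_jf_jL_j=\eta^2\Big(x\cdot\partial_x+\frac n2\Big)+\frac12\eta\,x\cdot\partial_x\eta,$$
which gives (E3). If $B\in\calB_k$ has the principal symbol $\beta$, then by \eqref{eq:dilation} and \eqref{eq:hamilton} that of $\calD B$ is
 $$-\eta^2\xi\cdot\partial_\xi\beta+\eta^2x\cdot\partial_x\beta-\eta\,(x\cdot\xi_x)\,\partial_w\eta\cdot\partial_\xi\beta,$$
where $\xi_x$ is dual to $x$. The first term equals $-(m-k)\eta^2\beta$, and the others are sums of terms with a factor $\eta x_\nu$. This gives (E2).

Let $w\in\cz^n$, and let $F_w$ be the real flat defined by those $\phi_j$ that vanish at $w$. If $\dim F_w\ge q$, then $F_w$ contains a flat $F$ of dimension $q$, and $\eta_F(w)\ne0$. So the common complex zeros of the $\eta_F$ with $\dim F=q$ lie on complexified flats of dimension less than $q$, where all elements of $I_{i-1}$ vanish. By Hilbert's Nullstellensatz, a power of $I_{i-1}$ lies in the ideal generated by the $\eta_F^2$. Lemma \ref{lem:ideal} yields (A5).

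By \eqref{eq:generators}, $\calN$ is generated by $m+\nz_0$. The claim follows from Theorem \ref{thm:abstract}.b) as in the proof of Corollary \ref{cor:heat}.a).
\end{proof}

\section{Appendix: Euler's differential equation}\label{sec:ode}

\begin{lemma}\label{lem:ode}
Let $F$ be smooth along the rays of $\Sigma$, with every $\theta^jF$ bounded on $\{\mu=\mu_0\}$. Let $P\ne0$ be a polynomial, and suppose that $P(\theta)F$ has an expansion of order $T$ with exponents in $Z$. Then $F$ has an expansion of any order $T'<T$ with exponents in $Z\cup P^{-1}(0)$. At an exponent $z\notin Z$, the power of $\log\mu$ is less than the multiplicity of $z$ as a zero of $P$.
\end{lemma}
\begin{proof}
By induction it suffices to solve $(\theta-z)F=G$. On each ray,
 $$F(\mu)=(\mu/\mu_0)^zF(\mu_0)+\mu^z\int_{\mu_0}^\mu\tau^{-z}G(\tau)\,\frac{d\tau}\tau.$$
A term $\mu^\zeta\log^k\mu$ of $G$ produces a multiple of $\mu^z$ and terms $\mu^\zeta\log^j\mu$, with $j\le k$ if $\zeta\ne z$ and $j=k+1$ if $\zeta=z$. The remainder of $G$ produces $O(\mu^{-T}(1+\log\mu))$ if $\re z\le-T$. If $\re z>-T$, write $\int_{\mu_0}^\mu=\int_{\mu_0}^\infty-\int_\mu^\infty$ to obtain a multiple of $\mu^z$ plus $O(\mu^{-T})$. All bounds are uniform in the ray.
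\end{proof}

\section{Appendix: Weighted Sobolev spaces}\label{sec:sobolev}

The edge vector fields are the sections of a vector bundle over $M$. A metric on this bundle makes the interior of $M$ a complete manifold of bounded geometry. Its Sobolev spaces are the $H_e^\sigma$, and all edge derivatives of $\log\rho$ are bounded. Hence the spaces $\calH^\sigma=\rho^\sigma H_e^\sigma$ form a complex interpolation scale in which test functions are dense. The same holds on the cones $\Gamma_p$ at singular points. We refer to \cite{Mazz}, \cite{AGR}, and to \cite{Shub} for bounded geometry.

\begin{lemma}\label{lem:sobolev}
\begin{itemize}
\item[a$)$] $|u|_{\sigma-\delta}\preceq\mu^{-\delta}(|u|_\sigma+\mu^\sigma\|u\|)$ for $0\le\delta\le\sigma$, on $M$ and on $\Gamma_p$.
\item[b$)$] For $\sigma>0$, the embedding $\calH^\sigma\to H$ belongs to every Schatten class of exponent larger than $n/\sigma$.
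\item[c$)$] There is a $C$ such that every $f\in\calA$, as an operator on $V_\pm$, satisfies $\limsup_{\mu\to\infty}\|f\|_\mu\le C\sup|f|$.
\end{itemize}
\end{lemma}
\begin{proof}
a) is the interpolation inequality.

b) If $X$ is a smooth vector field on $M$, then $\rho X$ is an edge vector field. Hence $\calH^j\subset H^j(M)$ for $j\in\nz_0$, and by interpolation $\calH^\sigma\subset H^\sigma(M)$. The singular values of $H^\sigma(M)\to H$ are $O(k^{-\sigma/n})$.

c) Edge vector fields map $\calA$ to $\rho\,\scrC^\infty(M)$. For $j\in\nz$ the product rule therefore gives $|fu|_j\le C\sup|f|\,|u|_j+C_f|u|_{j-1}$. By a), the norm of $f$ with respect to $|u|_j+\mu^j\|u\|$ is at most $C\sup|f|+O(\mu^{-1})$. Let $\Lambda\ge1$ be self-adjoint with $|u|_j$ equivalent to $\|\Lambda^ju\|$. For $0\le\sigma\le j$ the norm $|u|_\sigma+\mu^\sigma\|u\|$ is equivalent to $\|(\Lambda+\mu)^\sigma u\|$, uniformly in $\mu$. So we may interpolate with constants independent of $\mu$.
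\end{proof}

The following is a form of the mapping theorem of \cite{Mazz}.

\begin{lemma}\label{lem:bounded}
Let $\sigma_\pm\ge0$ and $\sigma_++\sigma_-\ge m-k$. Suppose that \eqref{eq:weights} holds with $\sigma_\pm$ in place of $\gamma_\pm$. Then $|\spk{Bu,v}|\preceq|u|_{\sigma_+}|v|_{\sigma_-}$ for every $B\in\calB_k$.
\end{lemma}
\begin{proof}
Put $\widetilde B=\rho^{\sigma_-}B\rho^{\sigma_+}$. The part of $\widetilde B$ coming from $\kappa_0$ is a uniform pseudodifferential operator of order $m-k$, so it maps $H_e^{\sigma_+}$ to $H_e^{-\sigma_-}$. For the other parts it suffices to prove boundedness on $H$. The part coming from $\calG$ is a Hilbert--Schmidt operator. The kernel of the part coming from $\kappa_1$ is bounded by a multiple of
 $$G(w,w')=\prod_i(\ell_i\ell_i')^{\eps-1/2}\varrho_i^{-q_i-1}$$
for some $\eps>0$. The density $G\,(\rho(w)\rho(w'))^{-1/2}\,dw\,dw'$ lifts to $\prod(\ell_i\ell_i')^\eps$ times a smooth b-density on $M_e^2$. By the push-forward theorem \cite{Melr}, its image under either projection is a bounded multiple of the b-density $dw/\rho$. This means that
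 $$\int G(w,w')\rho(w')^{-1/2}\,dw'\preceq\rho(w)^{-1/2},$$
and likewise with $w$ and $w'$ interchanged. Schur's test completes the proof.
\end{proof}

\end{document}
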